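\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[textheight=8.85in, textwidth=6.7in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{example}{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\one}{\mathbf 1}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\bF}{\overline{\mathcal F}}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}

\title[A Rohrlich--Lang theorem for $q$-products]{MacMahon's series and a Rohrlich--Lang theorem for $q$-products}
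\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
MacMahon's sums-of-divisors satisfy many identities because their generating product is a theta function. We show that there is essentially no other source of identities among infinite $q$-products. For arbitrary analytic arguments $\alpha=\alpha(q)$, and over the field of differentially algebraic functions, all algebraic and differential relations among the products $(\alpha;q)_\infty$ follow from the shift, reflection and distribution formulas. This is the analogue, for functions of $q$, of the Rohrlich--Lang conjecture on the Gamma function. We also determine all relations among Lambert series with arbitrary poles. As applications, MacMahon's series with a rational kernel $R$, finite at infinity, satisfy an algebraic differential equation exactly when $R(1/x)=R(x)$, and shifted partition identities exist only for symmetric sets of residues.
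\end{abstract}

\maketitle

\section{Introduction and Statement of Results}

The function $x/(1-x)^2$ does not change when $x$ is replaced by $1/x$. A good deal of arithmetic rests on this symmetry. For a rational function $R$ with $R(0)=0$, put
$$
\cU_a^R(q):=\sum_{0<k_1<\cdots<k_a}R(q^{k_1})\cdots R(q^{k_a}),\qquad
\cU_a^{R,\star}(q):=\sum_{0<k_1\leq\cdots\leq k_a}R(q^{k_1})\cdots R(q^{k_a}).
$$
The choice $R=x/(1-x)^2$ gives MacMahon's sums-of-divisors $\cU_a(q)$ \cite{MacMahon}. Writing $(x;q)_\infty:=\prod_{n\geq0}(1-xq^n)$, we have
$$
\sum_{a\geq0}(2-z-z^{-1})^a\,\cU_a(q)=\frac{(zq;q)_\infty(z^{-1}q;q)_\infty}{(q;q)_\infty^2},
$$
and the two products in the numerator combine into a theta function. From this, Andrews and Rose \cite{AR} deduced that the $\cU_a(q)$ are sums of quasimodular forms. Amdeberhan, Ono and Singh \cite{AOS} then obtained explicit formulas and many congruences.

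The kernel $R=x/(1-x)$ is just as natural, as it counts partitions with exactly $a$ different part sizes:
\begin{align*}
\cU_1^R(q)&=q+2q^2+2q^3+3q^4+2q^5+4q^6+\cdots,\\
\cU_2^R(q)&=q^3+2q^4+5q^5+6q^6+11q^7+13q^8+\cdots.
\end{align*}
Here the generating product is only half of a theta function. The same is true for partitions into most sets of residue classes. This raises the basic question: \emph{which identities do $q$-products satisfy, apart from those of theta functions?} We answer it completely.

The answer has a classical model. Rohrlich and Lang conjectured that all algebraic relations among the values of $\Gamma/\sqrt{2\pi}$ at rational points follow from the shift, reflection and multiplication formulas \cite{Lang}. Anderson, Brownawell and Papanikolas \cite{ABP} proved the analogue in positive characteristic, and there are recent functional results for $\Gamma$ itself \cite{DVP, EPZ}.

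To state the analogue for $q$-products, let $e(z):=e^{2\pi iz}$, $q:=e(\tau)$ and $\Theta:=q\frac{d}{dq}$. Fix any open disc in the $\tau$-plane with center on the real axis. Let $\cO$ and $\cM$ be the holomorphic and the meromorphic functions on this disc, and let $\cK$ be the field of meromorphic functions on its upper half. We define the differential field
$$
\cD:=\{f\in\cK\ :\ f \text{ satisfies an algebraic differential equation over }\cM\}.
$$
It contains all quasimodular forms. Functions are \emph{differentially independent} over a field if they and all of their derivatives are algebraically independent over it.

For $u\in\cO$, let $P(u):=(e(u);q)_\infty$, omitting the factor that vanishes identically if there is one. Up to factors in $\cM^\times$, the function $P(u)$ depends only on the image of $u$ in $T:=\cO/(\Z+\Z\tau)$, and
\begin{equation}\label{standard}
P(u)P(-u)=\vartheta(u),\qquad\qquad \prod_{w\in T,\ Nw=u}P(w)=P(u),
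\end{equation}
where $\vartheta(u):=P(u)P(\tau-u)$ is Jacobi's theta product. Accordingly, let $\cW$ be the \emph{universal odd distribution} on $T$ (compare \cite{Kubert}). This is the $\Q$-vector space generated by symbols $[u]$, for $u\in T$, subject to
$$
[u]+[-u]=0,\qquad\qquad \sum_{Nw=u}[w]=[u]\quad(N\geq1).
$$
A \emph{$q$-product} is an expression $\Pi=f\prod_iP(u_i)^{k_i}$ with $f\in\cM^\times$ and finitely many $k_i\in\Z$. Its \emph{class} is $[\Pi]:=\sum_ik_i[u_i]\in\cW$. A \emph{theta quotient} is a $q$-product of the form $f\prod_i\vartheta(u_i)^{k_i}$.

\begin{theorem}\label{Products}
The following are true:

\noindent
(i) If $[\Pi]=0$, then a positive power of $\Pi$ is a theta quotient, and $\Pi\in\cD$.

\noindent
(ii) If $[\Pi_1],\dots,[\Pi_r]$ are linearly independent, then $\Pi_1,\dots,\Pi_r$ are differentially independent over $\cD$.

\noindent
(iii) In any identity $f_1\Pi_1+\cdots+f_r\Pi_r=0$ with $f_i\in\cD$, the terms of each class sum to zero separately.
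\end{theorem}

In other words, every identity among $q$-products splits into pieces, and each piece is a common factor times an identity among roots of theta quotients.

\begin{example}
Suppose that $u_1,\dots,u_r$ are nonzero and pairwise non-proportional in the $\Q$-vector space $\cO/(\Q+\Q\tau)$. Then their classes are linearly independent, as we check at the end of Section~\ref{Section2}. Thus $(2;q)_\infty$, $(3;q)_\infty$, $(6;q)_\infty$, $(q^{\sqrt2};q)_\infty$ and $(2+q;q)_\infty$ are differentially independent over $\cD$.
\end{example}

\begin{remark}
An identity near $q=0$ whose arguments and coefficients are algebraic in $q$ continues analytically to the unit circle along all but finitely many radii. It is therefore covered by Theorem~\ref{Products}.
\end{remark}

We deduce Theorem~\ref{Products} from a result about Lambert series. Let $\cS$ be the space of functions $\varphi:\Q^2\to\C$ that, for some $N\geq 1$, are supported on $(N^{-1}\Z)^2$ and periodic modulo $(N\Z)^2$. Fix a $\Q$-subspace $\cV\subset\cO$ with $\cO=\cV\oplus\Q\oplus\Q\tau$ and $\C\subset\cV\oplus\Q$. The space of \emph{summands} is
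$$
\cF:=\bigoplus_{u\in\cV}\cS[m,n]\,e(mu),
$$
where $\cS[m,n]$ is spanned by the functions $\varphi(m,n)m^an^b$ with $\varphi\in\cS$ and $a,b\geq0$. For $F\in\cF$, we put
$$
L(F):=\sum_{n>0}\sum_{m>0}F(m,n)\,q^{mn}\in\cK,
$$
where the inner sums are evaluated as geometric series and their derivatives. Modulo $\cM$, every series $\sum_{n\geq1}n^bR(q^n)$ with $R\in\C(x)$ and $R(0)=0$ has this form.

For $t\in\Q^\times$, let $(F|t)(m,n):=F(tm,n/t)$. For $F\in\cS[m,n]$, the component with $u=0$, let $F^*(m,n):=F(n,m)$. Let $\bF$ be the quotient of $\cF$ by the span of all $F-F|t$ and $F-F^*$. For $t>0$, and for $F^*$, these operations only rearrange the double sum. The case $t=-1$ corresponds to an identity of Kronecker.

\begin{theorem}\label{Lambert}
The following are true:

\noindent
(i) If $F$ is zero in $\bF$, then $L(F)\in\cD$.

\noindent
(ii) If $F_1,\dots,F_r$ are linearly independent in $\bF$, then $L(F_1),\dots,L(F_r)$ are algebraically independent over $\cD$.
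\end{theorem}

Lemma~\ref{Basis} describes $\bF$ explicitly. We now return to MacMahon's series.

\begin{theorem}\label{Kernels}
If $R\in\C(x)$ satisfies $R(0)=0$ and $R(\infty)\neq\infty$, then the following are true:

\noindent
(i) If $R(1/x)=R(x)$, then every $\cU_a^R$ and $\cU_a^{R,\star}$ satisfies an algebraic differential equation over $\C(q)$. Otherwise, none of them with $a\geq1$ lies in $\cD$.

\noindent
(ii) The transcendence degree of $\cU_1^R,\dots,\cU_a^R$ over $\cD$ is
$$
a-\dim\{g\in y\,\C[y]\ :\ \deg g\leq a,\ \ g(R(1/x))=g(R(x))\}.
$$
\end{theorem}

\begin{example}
For $R=x/(1-x)$ we have $R(1/x)=-1-R(x)$, and the transcendence degree is $\lceil a/2\rceil$.
\end{example}

We conclude with partition functions. For a quasi-polynomial $c:\Z\to\Z$, let
$$
\mathcal E_c(q):=\prod_{n\geq1}(1-q^n)^{-c(n)},\qquad\qquad c^-(n):=c(n)-c(-n).
$$
If $c$ is the indicator of a union $S$ of residue classes, then $\mathcal E_c$ generates the number $p_S(n)$ of partitions with parts in $S$. If $c(n)=n$, it generates MacMahon's plane partition function $pp(n)$.

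\begin{theorem}\label{Partitions}
The following are true:

\noindent
(i) If $c^-=0$, then $\mathcal E_c\in\cD$. If $c_1^-,\dots,c_r^-$ are linearly independent, then $\mathcal E_{c_1},\dots,\mathcal E_{c_r}$ are differentially independent over $\cD$.

\noindent
(ii) Let $S,S'\subset\Z$ be finite unions of residue classes, and let $k\geq1$. If $p_S(n)=p_{S'}(n-k)$ for all large $n$, then $S=-S$ and $S'=-S'$.

\noindent
(iii) If the coefficients of $\mathcal E_c$ vanish on a residue class modulo $A$, then $c^-$ is supported on the multiples of some divisor $d>1$ of $A$.

\noindent
(iv) For every $A\geq1$, the $A$ series $\sum_{n\geq0}pp(An+B)q^{An+B}$, where $0\leq B<A$, are differentially independent over $\cD$.
\end{theorem}

Part (ii) concerns the shifted partition identities of Andrews \cite{Andrews}, and part (iii) concerns vanishing coefficients of the kind found by Richmond and Szekeres \cite{RS}.

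\begin{remark}
When the arguments contain a free variable $x$, relations can be studied with the Galois theory of $x\mapsto qx$ \cite{HS}. That tool is not available here. In the variable $q$, Pupyrev \cite{Pupyrev} used roots of unity to obtain partial results toward the expected independence of the odd $q$-zeta values (see \cite[\S5]{Zudilin}). That statement is the case $F=m^{2j}\one_{\Z^2}$ of Theorem~\ref{Lambert}. The preprint \cite{Pattern} proves differential transcendence in $q$ for certain quotients of Ramanujan's function with a moving argument.

Our proof uses the Stokes phenomenon at a root of unity. The Stokes data of individual $q$-products and Lambert series have been computed in many cases \cite{AM, BD, FR, GK}. The idea that such data constrain algebraic relations is due to Ramis and \'Ecalle (see \cite{MS}). The main new point is that, for arbitrary analytic arguments, these data detect everything in $\bF$.
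\end{remark}

\begin{remark}
Our results concern functions in characteristic zero. They say nothing about values at a given $q$, and they do not decide whether $pp(n)$ has congruences like those in \cite{AOS}. Relations inside $\cD$, such as the classical theta function identities, are taken as given.
\end{remark}

Section~\ref{Section2} contains the proof of Theorem~\ref{Lambert}, followed by that of Theorem~\ref{Products}. The applications are derived in Section~\ref{Section3}.

\section{Proofs of Theorems~\ref{Products} and \ref{Lambert}}\label{Section2}

\subsection{Nuts and Bolts}

For $a\geq0$, let $\ell_a(z)$ be the meromorphic continuation of $\sum_{m\geq1}m^ae(mz)$. It has period $1$, it is bounded away from $\Z$, and its polar part at $0$ is $a!\,(-2\pi iz)^{-a-1}$. For $y,v\in\Q$, put
$$
\varphi_{y,v}(m,n):=\one_\Z(m)\,e(my)\,\one_{v+\Z}(n).
$$
As $y$ and $v$ run over $\Q/\Z$, these form a basis of the functions in $\cS$ that are supported on $m\in\Z$ and have period $1$ in $n$. We call $\varphi_{y,v}\,m^an^be(mu)$ an \emph{atom}. Its series is
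\begin{equation}\label{atom}
L\big(\varphi_{y,v}\,m^an^be(mu)\big)=\sum_{0<\nu\in v+\Z}\nu^b\,\ell_a(u+y+\nu\tau).
\end{equation}
For any $F\in\cF$ and all sufficiently divisible $N$, the summand $F|\frac1N$ is a linear combination of atoms.

We grade $\cF$ and $\bF$ by the degree $a+b$. Let $\bF_0$ be the image of $\cS[m,n]$ in $\bF$, and let $\cV_0$ contain one nonzero element from each $\Q$-line in $\cV$. As $\Q^\times$ acts freely on $\cV\setminus\{0\}$, we have
\begin{equation}\label{decomp}
\bF\cong\bF_0\oplus\bigoplus_{u\in\cV_0}\cS[m,n]\,e(mu).
\end{equation}
By a \emph{character} we mean a function $\chi(m)=\chi_0(m)m^a$, where $\chi_0$ is a primitive Dirichlet character and $a\geq0$, extended by zero from $\Z$ to $\Q$. For $F\in\cS[m,n]$ and $\omega\in\Q^\times$, we define the finite sum
$$
\sigma_F(\omega):=\sum_{(m,n)\in\Q^2,\ mn=\omega}F(m,n).
$$

\begin{lemma}\label{Basis}
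The following are true:

\noindent
(i) A basis of $\bF_0$ is given by the classes of $\chi(m/d)\psi(n)$, where $d\in\Q_{>0}$ and $\{\chi,\psi\}$ is an unordered pair of characters with $\chi(-1)\psi(-1)=1$.

\noindent
(ii) An element $F\in\cS[m,n]$ is zero in $\bF_0$ if and only if $\sigma_F(\omega)=0$ for all $\omega>0$.

\noindent
(iii) Multiplication by $mn$ is injective on $\bF$.
\end{lemma}

\begin{proof}
Periodic functions on $\Z$ are spanned by the functions $\chi_0(m/d)$ with $d\geq1$ an integer. Hence $\cS[m,n]$ is spanned by the $\chi(m/d)\psi(n/d')$ with $d,d'\in\Q_{>0}$. In $\bF_0$ we may take $d'=1$, and we may interchange $\chi$ and $\psi$. The relation with $t=-1$ kills the terms with $\chi(-1)\psi(-1)=-1$. So the elements in (i) span.

The map $F\mapsto\sigma_F$ factors through $\bF_0$. On $\Q_{>0}$, it sends these elements to the Dirichlet convolutions $2(\chi*\psi)(\omega/d)$. For (i) and (ii), it suffices to show that these functions are linearly independent.

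Suppose that $\sum_jh_j=0$, where $h_j$ collects the terms of the $j$th pair, and put $\lambda_j:=\chi_j+\psi_j$. For fixed $\omega$ and distinct large primes $p_i$, we have
$$
h_j\Big(\omega\prod_i p_i\Big)=h_j(\omega)\prod_i\lambda_j(p_i).
$$
By Dirichlet's theorem and the independence of characters, if $k\neq j$ then $\lambda_k(p)\neq\lambda_j(p)$ for infinitely many primes $p$. Choose such a large prime $p_k$ for each $k\neq j$, all distinct. Applying the operators $h(\omega)\mapsto h(p_k\omega)-\lambda_k(p_k)h(\omega)$ to the relation gives $h_j(\omega)=0$. If some coefficient in $h_j$ were nonzero, then evaluating at the least corresponding $d$ would give a contradiction.

Claim (iii) follows from (ii) and \eqref{decomp}, since $\sigma_{mnF}(\omega)=\omega\,\sigma_F(\omega)$.
\end{proof}

The next lemma is classical, and it proves Theorem~\ref{Lambert} (i).

\begin{lemma}\label{Kronecker}
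Every theta quotient lies in $\cD$, and $L(F)-L(F|{-1})\in\cD$ for every $F\in\cF$. If all $u$ occurring in $F$ are constant, then $L(F)-L(F|{-1})$ is differentially algebraic over $\C(q)$.
\end{lemma}

\begin{proof}
First let $z$ be an independent variable, and put $Z:=\partial_z\log\vartheta(z)$. The ring
$$
J:=\C[e(z),(1-e(z))^{-1},E_2,E_4,E_6,Z,\partial_zZ,\partial_z^2Z]
$$
is stable under $\partial_z$ and $\partial_\tau$, and it contains $\partial_\tau\log\vartheta$. This follows from the Weierstrass equation, the heat equation, and Ramanujan's equations for the Eisenstein series $E_2,E_4,E_6$. Kronecker's identity (see \cite[\S3]{Zagier}) states that
$$
\frac{(q;q)_\infty^2\,\vartheta(z+s)}{\vartheta(z)\vartheta(s)}=\frac1{1-e(z)}+\frac1{1-e(s)}-1+\sum_{m,n\geq1}\big(e(mz+ns)-e(-mz-ns)\big)q^{mn}.
$$
Expanding at $s=0$ and differentiating in $z$, we find that $J$ contains
$$
K_{a,b}(z):=\sum_{n\geq1}n^b\big(\ell_a(z+n\tau)-(-1)^{a+b}\ell_a(-z+n\tau)\big).
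$$
Now substitute $z\in\cO\setminus(\Z+\Z\tau)$. The image of $J$ generates a differential field of finite transcendence degree over $\cM$, so $\vartheta(z)$ and $K_{a,b}(z)$ lie in $\cD$. If $dz/d\tau$ is constant, then $\C(q)$ may replace $\cM$. The same conclusions hold for $z=0$, since $\vartheta(0)=(q;q)_\infty^2$ and $K_{a,b}(0)\in\C[E_2,E_4,E_6]$.

We may assume that $F$ is the atom in \eqref{atom}, with $0\leq v<1$. Put $z:=u+y+v\tau$. Then
$$
L(F)-L(F|{-1})=\sum_{j=0}^b\binom bj v^{b-j}K_{a,j}(z),
$$
apart from the additional term $v^b\ell_a(z)$ when $v>0$.
\end{proof}

Choose a rational number $x_0$ in the disc. The substitution $\tau\mapsto\tau+x_0$ translates $\cV$ and multiplies summands by $e(mnx_0)$. This multiplication preserves $\cS$ and commutes with $F\mapsto F|t$ and $F\mapsto F^*$. In proving Theorem~\ref{Lambert} (ii), \emph{we may therefore assume that the disc contains $0$.}

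Let $\cR\supset\cM$ be the field generated by $\log\tau$ and the germs of functions meromorphic at $0$. Sectors and rays will lie on the Riemann surface of $\log\tau$, and all statements about them refer to sufficiently small $|\tau|$. A function is \emph{moderate} if it is $O(|\tau|^{-C})$ for some $C$. It is \emph{exponentially small} if it is $O(e^{-c/|\tau|})$ for some $c>0$. Elements of $\cR$ are holomorphic and moderate on every sector of finite opening. We require two standard results.

\begin{lemma}\label{Watson}
Suppose that $f$ is holomorphic and moderate on an open sector of opening greater than $\pi$. If $f$ is exponentially small on one ray of the sector, then $f=0$.
\end{lemma}

\begin{proof}
In the variable $1/\tau$, the Phragm\'en--Lindel\"of indicator of $f$ is nowhere positive, and it is negative in one direction. By trigonometric convexity it is negative in every interior direction. Thus $f$ decays exponentially on a closed half-plane, and so it vanishes (see \cite[\S\S5.7--5.8]{Titchmarsh}).
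\end{proof}

\begin{lemma}\label{SML}
Let $g_j$ be polynomials over a field of characteristic zero, and let $\lambda_j$ be nonzero elements of that field. Suppose that $\sum_jg_j(p)\lambda_j^p=0$ for infinitely many positive integers $p$. If $\lambda_1/\lambda_j$ is not a root of unity for any $j\neq1$, then $g_1=0$.
\end{lemma}

\begin{proof}
By the Skolem--Mahler--Lech theorem \cite{Lech}, the sum vanishes on an infinite arithmetic progression, say with difference $d$. The claim follows because $\lambda_1^d\neq\lambda_j^d$ for $j\neq1$.
\end{proof}

\subsection{Stokes coefficients}

If $\varphi\in\cS$ has period $N$, let $\int\varphi:=N^{-2}\sum\varphi(m,n)$, where the sum is over $\Q^2/(N\Z)^2$. The Fourier transform
$$
\widehat\varphi(\mu,\eta):=\int\varphi(m,n)\,e(-m\eta-n\mu)
$$
is a bijection of $\cS$ which commutes with $\varphi\mapsto\varphi|t$ and $\varphi\mapsto\varphi^*$. In particular, we have
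\begin{equation}\label{fourier}
\widehat\varphi_{y,v}(\mu,\eta)=\one_\Z(\mu)\,e(-\mu v)\,\one_{y+\Z}(\eta).
\end{equation}
The polynomials
$$
Q_{a,b}(X,Y):=\sum_{k=0}^{\min(a,b)}k!\binom ak\binom bk\frac{(-\tau)^{k-a-b-1}}{(2\pi i)^k}X^{a-k}Y^{b-k}
$$
form a basis of $\cR[X,Y]$. Like the monomials $X^aY^b$, they satisfy
\begin{equation}\label{Qsym}
Q_{a,b}(tX,Y/t)=t^{a-b}Q_{a,b}(X,Y),\qquad Q_{a,b}(X,Y)=Q_{b,a}(Y,X).
\end{equation}
For $\omega\in\C^\times$ and $F=\varphi\, m^an^be(mu)$, we define the finite sum
$$
S_\omega(F):=\sum_{\substack{(\mu,\eta)\in\Q^2\\ \mu(u(0)+\eta)=\omega}}\widehat\varphi(\mu,\eta)\,Q_{a,b}(\mu,u+\eta)\,e\Big(-\mu\,\frac{u-u(0)}{\tau}\Big)\in\cR.
$$
We extend $S_\omega$ linearly to $\cR\otimes_\C\cF$. By \eqref{Qsym}, it factors through $\cR\otimes_\C\bF$.

Different arguments $u$ can contribute to the same $\omega$, since their values at $0$ may be related in any way. The next result shows that these contributions cannot always cancel.

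\begin{proposition}\label{Detect}
If $F\in\cR\otimes\bF$ satisfies $S_\omega(F)=0$ for all $\omega\in\C^\times$, then $F=0$.
\end{proposition}

\begin{proof}
By \eqref{decomp}, we may represent $F$ as $\sum_{j=0}^s\sum_{a,b}\varphi_{j,a,b}\,m^an^be(mu_j)$. Here $u_0=0$, the elements $u_1,\dots,u_s\in\cV_0$ are distinct, and $\varphi_{j,a,b}\in\cR\otimes\cS$. Put
$$
H_j(\mu,\eta;X,Y):=\sum_{a,b}\widehat\varphi_{j,a,b}(\mu,\eta)Q_{a,b}(X,Y),\qquad
\lambda_{j,\mu}:=e\Big(-\mu\,\frac{u_j-u_j(0)}\tau\Big).
$$
Choose $N$ so that all $\widehat\varphi_{j,a,b}$ are supported on $\Lambda:=(N^{-1}\Z)^2$ and have period $N$, and so that every rational $u_j(0)$ lies in $N^{-1}\Z$. Let $Z_\omega$ be the finite set of triples $(j,\mu,\eta)$ with $(\mu,\eta)\in\Lambda$ and $\mu(u_j(0)+\eta)=\omega$.

Fix $\omega$, and let $p\equiv1\pmod{N^2}$ be a large prime. Each $(j,\mu,\eta)\in Z_\omega$ gives the element $(j,p\mu,\eta)$ of $Z_{p\omega}$. If $u_j(0)\in\Q$, then it also gives $(j,\mu,\eta+(p-1)(u_j(0)+\eta))$. This lists each element of $Z_{p\omega}$ once. Indeed, if $u_j(0)\notin\Q$, then the equation has at most one solution in $\Q^2$, and the large prime $p$ does not affect its denominators. If $u_j(0)\in\Q$, then $p$ divides exactly one of the two factors of $p\omega$.

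These substitutions do not change $(\mu,\eta)$ modulo $N$. Therefore, we have
\begin{equation}\label{exppoly}
0=S_{p\omega}(F)=\sum_{(j,\mu,\eta)\in Z_\omega}H_j(\mu,\eta;p\mu,u_j+\eta)\,\lambda_{j,\mu}^{\,p}+g(p),
\end{equation}
where $g$ is a polynomial over $\cR$ which is zero unless $\omega\in\Q$.

Let $(i,\mu,\eta)\in Z_\omega$ with $i\geq1$. Suppose that $\lambda_{i,\mu}/\lambda_{j,\mu'}$ is a root of unity for some $(j,\mu',\eta')\in Z_\omega$. The functions $\mu(u_i+\eta)$ and $\mu'(u_j+\eta')$ agree at $0$, so their difference lies in $\Q\tau$. This forces $\mu u_i=\mu'u_j$, and hence $(j,\mu',\eta')=(i,\mu,\eta)$. If $\lambda_{i,\mu}$ is itself a root of unity, then $u_i\in u_i(0)+\Q\tau$. In that case $u_i(0)\notin\Q$, so that $\omega\notin\Q$ and $g=0$.

Lemma~\ref{SML} now applies to \eqref{exppoly}. It gives $H_i(\mu,\eta;X,u_i+\eta)=0$ whenever $\mu(u_i(0)+\eta)\neq0$. Letting $\eta$ run through a class modulo $N$, we get $H_i(\mu,\eta;X,Y)=0$ for $\mu\neq0$, and then for all $\mu$ by periodicity. Hence $\varphi_{i,a,b}=0$ for all $i\geq1$.

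Only $j=0$ remains. Now $S_\omega(F)=\sigma_H(\omega)$ for $\omega\in\Q^\times$, where $H(m,n):=H_0(m,n;m,n)$. By Lemma~\ref{Basis} (ii), $H$ is zero in $\cR\otimes\bF_0$. The map $F\mapsto H$ is an automorphism of $\cR\otimes\cS[m,n]$, and by \eqref{Qsym} it commutes with the operations that define $\bF_0$. So $F$ is zero as well.
\end{proof}

\subsection{Continuation across the unit circle}

The series $L(F)$ need not continue across $|q|=1$. However, they do so up to exponentially small terms, and the $S_\omega(F)$ measure the ambiguity. We extend $L$ linearly to $\cM\otimes\cF$.

\begin{lemma}\label{Sectors}
Let $F_1,\dots,F_r\in\cM\otimes\cF$. There are $0<\varepsilon<\pi/8$ and angles $\beta_1<\cdots<\beta_K=\beta_1+2\pi$, with $0<\beta_1<\pi$ and $\beta_{k+1}-\beta_k<\pi/2$, together with holomorphic moderate functions $\psi_{k,i}$ on the sectors
$$
\Sigma_k:=\{\beta_k-\pi-\varepsilon<\arg\tau<\beta_k+\varepsilon\},
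$$
for which the following are true:

\noindent
(i) The difference $L(F_i)-\psi_{1,i}$ is exponentially small on the ray $\arg\tau=\beta_1$.

\noindent
(ii) The set $\Omega$ of $\omega$ with some $S_\omega(F_i)\neq0$ has finitely many elements in each bounded set. It is the union of the sets $\Omega_k:=\{\omega\in\Omega:\beta_k<\arg(-\omega)<\beta_{k+1}\}$.

\noindent
(iii) On each ray with $\beta_{k+1}-\pi+\varepsilon<\arg\tau<\beta_k-\varepsilon$, we have
$$
\psi_{k,i}-\psi_{k+1,i}=\sum_{\omega\in\Omega_k}S_\omega(F_i)\,e(-\omega/\tau).
$$
This sum is exponentially small. For each $\omega_0\in\Omega_k$, the terms with $|e(-\omega/\tau)|<|e(-\omega_0/\tau)|$ add up to $e(-\omega_0/\tau)$ times an exponentially small function.
\end{lemma}

\begin{proof}
Both $L$ and $S_\omega$ are linear and invariant under $F\mapsto F|\frac1N$, so it suffices to treat finitely many atoms. For the atom $F$ in \eqref{atom}, put $w:=u+y$ and
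$$
G(\nu):=\nu^b\ell_a(w+\nu\tau).
$$
The poles of $G$ are among the points $\nu_j:=(j-w)/\tau$, where $j\in\Z$.

\smallskip
\noindent\emph{Choice of contours.}
Call $\beta$ \emph{regular} if $e^{i\beta}\notin\R$ and, for each of our atoms, the line $e^{i\beta}\R$ contains no nonzero point of $\Z-w(0)$. The other angles form a closed countable set. Hence we can choose the $\beta_k$ and $\varepsilon$ so that every angle within $2\varepsilon$ of some $\beta_k$ is regular. By \eqref{fourier}, every $\omega\in\Omega$ has the form $\mu(w(0)-j)$ with $\mu,j\in\Z$. This proves (ii).

If $j=w(0)$, then $\nu_j$ stays bounded as $\tau\to0$. Choose $\xi\in v+\frac12+\Z$ positive and so large that this pole, when present, stays at distance at least $1$ from the region $|\arg(\nu-\xi)|\leq\pi-\varepsilon$. Put
$$
\kappa_\pm(\nu):=\frac1{e(\mp(\nu-v))-1},\qquad\text{so that}\quad \kappa_\pm(\nu)=\sum_{\mu\geq1}e(\pm\mu(\nu-v))\ \text{ for }\pm\operatorname{Im}\nu>0.
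$$
For $\tau\in\Sigma_k$, choose $\theta\in[\varepsilon,\pi-\varepsilon]$ with $|\theta+\arg\tau-\beta_k|\leq2\varepsilon$, and define
$$
I_k(\tau):=\int_{\xi}^{\xi+e^{i\theta}\infty}G\kappa_+\,d\nu+\int_{\xi}^{\xi-e^{i\theta}\infty}G\kappa_-\,d\nu.
$$
On these contours, $\nu\tau$ lies within $O(|\tau|)$ of a line through $0$ whose angle is within $2\varepsilon$ of $\beta_k$. So $w+\nu\tau$ stays a fixed distance from every integer $j\neq w(0)$. If $w(0)\in\Z$, it also stays at distance at least $|\tau|$ from $w(0)$. Thus $G(\nu)=O(|\nu|^b|\tau|^{-a-1})$, while $\kappa_\pm$ decays exponentially. By Cauchy's theorem, $I_k$ does not depend on the choice of $\theta$. It is therefore holomorphic and moderate on $\Sigma_k$.

\smallskip
\noindent\emph{Rotating the contours.}
The polar part of $\ell_a$ gives
\begin{equation}\label{residue}
2\pi i\operatorname*{Res}_{\nu=\nu_j}G(\nu)e(\mu(\nu-v))=e(-\mu v)\,Q_{a,b}(\mu,w-j)\,e\Big(-\mu\,\frac{w-j}{\tau}\Big).
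\end{equation}
Fix $\arg\tau$, and turn one of the two contours between two values $\theta\in[\varepsilon,\pi-\varepsilon]$ for which $\theta+\arg\tau$ is regular. Large arcs that pass between the poles contribute nothing in the limit. The poles crossed are the $\nu_j$ with $j\neq w(0)$ for which the direction of $(j-w(0))/\tau$ is swept out. So the integral changes by a sum of terms \eqref{residue}, with $\mu>0$ for $\kappa_+$ and $\mu<0$ for $\kappa_-$.

For such a term, put $\omega:=\mu(w(0)-j)$. Then $\operatorname{Im}(-\omega/\tau)\geq|\omega/\tau|\sin\varepsilon$, and both $|\mu|$ and $|j|$ are $O(|\omega|)$. The term is therefore
\begin{equation}\label{bound}
O\big(|\tau|^{-C}e^{C|\omega|}\,|e(-\omega/\tau)|\big),
\end{equation}
and there are $O(B^2)$ terms with $|\omega|\leq B$. It follows that the sum is exponentially small, and that its tails behave as in (iii).

On a ray as in (iii), we compute $I_k$ with $\theta=\beta_k-\arg\tau$ and $I_{k+1}$ with $\theta=\beta_{k+1}-\arg\tau$. Both contours turn counterclockwise, so \eqref{fourier} and \eqref{residue} give
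\begin{equation}\label{jump}
I_k-I_{k+1}=\sum_{\omega\in\Omega_k}S_\omega(F)\,e(-\omega/\tau).
\end{equation}

\smallskip
\noindent\emph{Comparison with $L(F)$.}
Let $\arg\tau=\beta_1$. On the wedge $|\arg(\nu-\xi)|\leq\varepsilon$, the function $G$ is holomorphic and decays exponentially. We integrate $G\kappa_-$ around this wedge and use $\kappa_++\kappa_-=-1$. This gives the Abel--Plana formula
$$
L(F)=\rho+\int_\xi^{\xi+e^{i\varepsilon}\infty}G\kappa_+\,d\nu+\int_\xi^{\xi+e^{-i\varepsilon}\infty}G\kappa_-\,d\nu,\qquad
\rho:=\sum_{\substack{\nu\in v+\Z\\0<\nu<\xi}}G(\nu)+\int_\xi^\infty G\,d\nu.
$$
Turn the second contour from the angle $-\varepsilon$ to $\varepsilon-\pi$. By \eqref{bound}, we see that $L(F)-\rho-I_1$ is exponentially small.

It remains to check that $\rho\in\cR$. This is clear for the finite sum. The integral equals
$$
\tau^{-b-1}\int_{\xi\tau}^{e^{i\beta_1}\infty}z^b\ell_a(w+z)\,dz,
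$$
which is meromorphic at $\tau=0$ if $w(0)\notin\Z$. If $w(0)=j\in\Z$, split the path at a small fixed point $z_1$, and subtract the polar part of $\ell_a$ on the first piece. What is left is again meromorphic. The polar part contributes a polynomial in $\tau^{-1}$, $w$, $(w-j+z_1)^{\pm1}$, $(w-j+\xi\tau)^{\pm1}$, $\log(w-j+z_1)$ and $\log(w-j+\xi\tau)$, and these lie in $\cR$. By \eqref{jump}, the functions $\rho+I_k$ have all of the required properties.
\end{proof}

\begin{proposition}\label{OverM}
If $F_1,\dots,F_r\in\cM\otimes\cF$ are linearly independent over $\cM$ in $\cM\otimes\bF$, then $L(F_1),\dots,L(F_r)$ are algebraically independent over $\cM$.
\end{proposition}

\begin{proof}
Suppose not. Write $\psi_k:=(\psi_{k,i})_i$ and $S_\omega:=(S_\omega(F_i))_i\in\cR^r$. By Lemma~\ref{Watson}, a polynomial $\Phi\in\cR[X_1,\dots,X_r]$ satisfies $\Phi(\psi_k)=0$ as soon as $\Phi(\psi_k)$ is exponentially small on one ray of $\Sigma_k$. By Lemma~\ref{Sectors} (iii), the ideal
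$$
\mathfrak p:=\{\Phi\ :\ \Phi(\psi_k)=0\}
$$
is therefore independent of $k$. By Lemma~\ref{Sectors} (i), it is nonzero. Choose a nonzero $\Phi\in\mathfrak p$ of least total degree. Since $\Phi$ is not constant, the space
$$
W:=\{\gamma\in\cR^r\ :\ \gamma\cdot\nabla\Phi=0\}
$$
is a proper subspace of $\cR^r$. For $\gamma\in W$, we have $\Phi(X+s\gamma)=\Phi(X)$ identically in $s$.

We claim that every $S_\omega$ lies in $W$. Suppose that this fails for some element of $\Omega_k$. Choose a ray as in Lemma~\ref{Sectors} (iii) on which the countably many numbers $|e(-\omega/\tau)|$, for $\omega\in\Omega_k$, are distinct. Among the $\omega\in\Omega_k$ with $S_\omega\notin W$, let $\omega_0$ be the one for which this number is largest. The finitely many larger terms of $\psi_k-\psi_{k+1}$ do not affect $\Phi$. Taylor's formula gives
$$
0=\Phi(\psi_k)-\Phi(\psi_{k+1})=e(-\omega_0/\tau)\Big((S_{\omega_0}\cdot\nabla\Phi)(\psi_{k+1})+O(e^{-c/|\tau|})\Big).
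$$
Thus $S_{\omega_0}\cdot\nabla\Phi$ is a nonzero element of $\mathfrak p$ of smaller degree than $\Phi$. This contradiction proves the claim.

A nonzero linear form that vanishes on $W$ now gives a nontrivial $\cR$-linear combination $F$ of the $F_i$ with $S_\omega(F)=0$ for all $\omega$. This contradicts Proposition~\ref{Detect}.
\end{proof}

\subsection{Proof of Theorem~\ref{Lambert}}

Part (i) follows from Lemma~\ref{Kronecker}. For (ii), we let $\Theta$ act on $\cM\otimes\cF$ by
$$
\Theta\big(fFe(mu)\big):=\big(\Theta f+(mn+mu')f\big)Fe(mu)\qquad(f\in\cM,\ F\in\cS[m,n]),
$$
where $u'=du/d\tau$. Then $\Theta$ commutes with $L$, and it is multiplication by $mn$ up to terms of lower degree.

Choose homogeneous $B_\lambda\in\cF$ whose classes form a basis of $\bF/mn\bF$. By Lemma~\ref{Basis} (iii), the $(mn)^jB_\lambda$ with $j\geq0$ form a basis of $\bF$. Hence the $\Theta^jB_\lambda$ form an $\cM$-basis of $\cM\otimes\bF$. By Proposition~\ref{OverM}, the series $L(B_\lambda)$ are differentially independent over $\cM$. They remain so over the differentially algebraic extension $\cD$, by the additivity of differential transcendence degree \cite[Ch.~II]{Kolchin}. Consequently,
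\begin{equation}\label{ring}
\cD[L(F):F\in\cF]\ \text{ is a polynomial ring over $\cD$ in the variables }\Theta^jL(B_\lambda).
\end{equation}
Indeed, by part (i), every $L(F)$ with $F\in\cM\otimes\cF$ has degree at most one in these variables. The coefficients of its linear part are the coordinates of $F$ in the basis $\Theta^jB_\lambda$. This proves (ii), and more generally its analogue for $\cM$-linearly independent elements of $\cM\otimes\bF$. \qed

\medskip
Let $\cL$ be the fraction field of the ring \eqref{ring}. We record the following consequence.

\begin{lemma}\label{Split}
Let $y_1,\dots,y_r\in\cK^\times$ satisfy $\Theta y_i/y_i\in L(F_i)+\cD$, where the $F_i$ are pairwise distinct in $\cM\otimes\bF$. Then $y_1,\dots,y_r$ are linearly independent over $\cL$.
\end{lemma}

\begin{proof}
Take a shortest relation $\sum f_iy_i=0$ with all $f_i\in\cL^\times$, and suppose that it involves $y_1$ and $y_2$. All of its terms have the same logarithmic derivative, as otherwise differentiation would give a shorter relation. Thus $\Theta y_1/y_1-\Theta y_2/y_2=\Theta f/f$, where $f=f_2/f_1$. The left side has degree one in the variables of \eqref{ring}. The right side has degree at most zero, because $\Theta$ does not raise degrees. This is a contradiction.
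\end{proof}

\subsection{Proof of Theorem~\ref{Products}}

If $[\Pi]=0$, then a positive multiple of the formal sum $\sum k_i[u_i]$ is an integral combination of the defining relations of $\cW$. Claim (i) follows from \eqref{standard} and Lemma~\ref{Kronecker}.

Write $u\in\cO$ as $u^\flat+y+v\tau$, with $u^\flat\in\cV$ and $y,v\in\Q$, and put $\delta_u:=\varphi_{y,v}\,e(mu^\flat)$. The $\delta_u$, for $u\in T$, are the atoms of degree zero. By \eqref{atom}, we have
\begin{equation}\label{logder}
\frac{\Theta P(u)}{P(u)}\equiv-L\big(n\delta_u+(u^\flat)'\delta_u\big)\pmod{\cM}.
\end{equation}
Directly from the definitions, we also have
\begin{equation}\label{dist}
(n\delta_u)|{-1}=-n\delta_{-u},\qquad\qquad (n\delta_u)\big|\tfrac1N=\sum_{Nw=u}n\delta_w.
\end{equation}

We construct a linear map $\pi$ from the degree one part of $\bF$ to $\cW\otimes\C$ with $\pi(n\delta_u)=[u]$. If $F\in n\cS e(mu)$, write $F|\frac1N=\sum_wc_w\,n\delta_w$ for a sufficiently divisible $N$, and put $\pi(F):=\sum_w c_w[w]$. By \eqref{dist}, this is independent of $N$ and invariant under $F\mapsto F|t$. Put $\pi(F):=\pi(F^*)$ for $F\in m\cS$, and put $\pi(F):=0$ for $F\in m\cS e(mu)$ with $u\neq0$. Then $\pi$ respects all of the relations that define $\bF$.

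By \eqref{logder}, we have $\Theta\Pi_i/\Pi_i\equiv-L(F_i)\pmod{\cM}$, where $F_i$ has degree at most one, and $\pi$ maps its degree one part to $[\Pi_i]$. Suppose that the $[\Pi_i]$ are linearly independent. Comparing terms of highest degree and using Lemma~\ref{Basis} (iii), we see that the $\Theta^jF_i$ are linearly independent in $\cM\otimes\bF$. By \eqref{ring}, the $\Theta\Pi_i/\Pi_i$ are differentially independent over $\cD$. Hence so are the $\Pi_i$, which proves (ii).

By (i), the quotient of two products of the same class lies in $\cD$. Products of different classes have different $F_i$ in $\cM\otimes\bF$. So (iii) follows from Lemma~\ref{Split}, and it even holds for coefficients $f_i\in\cL$. \qed

\medskip
By \eqref{dist}, the rule $[u]\mapsto n\delta_u$ defines a map $\cW\to\bF$. The arguments in the example after Theorem~\ref{Products} are sent to nonzero elements of distinct summands of \eqref{decomp}, so their classes are independent.

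\section{Proofs of Theorems~\ref{Kernels} and \ref{Partitions}}\label{Section3}

\subsection{Proof of Theorem~\ref{Kernels}}

By partial fractions, $R(x)=\sum_{m\geq1}r(m)x^m$, where $r$ is an exponential polynomial on $\Z$. We write $r(m)=\sum_ur_u(m)e(mu)$, with constants $u\in\cV$ and quasi-polynomials $r_u$. Then $\sum_{n\geq1}R(q^n)=L(F_R)$, where $F_R:=r(m)\one_{\Z^2}(m,n)$.

\begin{lemma}\label{Symmetric}
The following are equivalent: $F_R$ is zero in $\bF$; the function $r$ is odd; and $R(1/x)=R(x)$.
\end{lemma}

\begin{proof}
We have $R(1/x)=R(\infty)-\sum_{m\geq1}r(-m)x^m$. Moreover, $R(1/x)-R(x)$ changes sign under $x\mapsto1/x$, so it is zero if it is constant. Hence the last two conditions are equivalent. They imply the first, because then $F_R|{-1}=-F_R$.

For the converse, we may replace $r$ by its even part, and we must show that $r=0$. The component of $F_R$ in $\bF_0$ vanishes, so Lemma~\ref{Basis} (ii) gives $\sum_{m\mid\omega}r_0(m)=0$ for all $\omega\geq1$. Thus $r_0=0$. For $u\in\cV_0$, the corresponding component in \eqref{decomp} is
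$$
2\sum_{t>0}r_{tu}(m/t)\,\one_{t\Z}(m)\,\one_{t^{-1}\Z}(n)\,e(mu).
$$
The functions $\one_{t^{-1}\Z}$ with $t>0$ are linearly independent, so every $r_{tu}$ is zero.
\end{proof}

Put $p_j:=\sum_{n\geq1}R(q^n)^j=L(F_{R^j})$. By Newton's identities, each of $\cU_a^R$ and $\cU_a^{R,\star}$ is $p_1^a/a!$ plus a polynomial in $p_1,\dots,p_a$ of total degree less than $a$.

If $R(1/x)=R(x)$, then $2p_j=L(F_{R^j})-L(F_{R^j}|{-1})$ is differentially algebraic over $\C(q)$ by Lemma~\ref{Kronecker}. Otherwise, Lemma~\ref{Symmetric} shows that $p_1$ has degree one in the ring \eqref{ring}, while every $p_j$ has degree at most one. Then $\cU_a^R$ and $\cU_a^{R,\star}$ have degree exactly $a$, and so they do not lie in $\cD$. This proves (i).

The series $\cU_1^R,\dots,\cU_a^R$ generate the same field as $p_1,\dots,p_a$. By Theorem~\ref{Lambert}, its transcendence degree over $\cD$ is the rank of $F_R,\dots,F_{R^a}$ in $\bF$. Claim (ii) follows by applying Lemma~\ref{Symmetric} to the functions $g(R)$. \qed

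\subsection{Proof of Theorem~\ref{Partitions}}

Let $G_c:=n\,c(n)\one_{\Z^2}(m,n)$. For a root of unity $\zeta$ and a positive integer $\omega$, we have
\begin{equation}\label{twist}
\Theta\log\mathcal E_c(\zeta q)=L(\zeta^{mn}G_c),\qquad\qquad \sigma_{\zeta^{mn}G_c}(\omega)=\zeta^\omega\sum_{n\mid\omega}n\,c^-(n).
\end{equation}
By Lemma~\ref{Basis} (ii) and M\"obius inversion, $G_c$ is zero in $\bF$ exactly when $c^-=0$.

(i) The first claim follows from Theorem~\ref{Lambert} (i). For the second, expand each $c_i^-$ in the functions $\psi(n/d)$, where the $\psi$ are odd characters and the $d$ are positive integers. In $\bF$, the element $2(mn)^jG_{c_i}$ is the same combination of the summands $m^j\one_\Z(m)\cdot n^{j+1}\psi(n/d)$. These are nonzero multiples of basis elements from Lemma~\ref{Basis} (i). They are distinct for distinct $(j,\psi,d)$, because the second character always has the larger degree. So the $(mn)^jG_{c_i}$ are linearly independent in $\bF$, and Theorem~\ref{Lambert} (ii) applies.

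(ii) Let $c$ and $c'$ be the indicators of $S$ and $S'$. The hypothesis says that $\mathcal E_c-q^k\mathcal E_{c'}=f\cdot\mathcal E_0$, where $f$ is a polynomial with constant term $1$ and $\mathcal E_0=1$. By (i) and Lemma~\ref{Split}, the terms whose exponents have the same odd part cancel among themselves. None of the three terms is zero, so all three have the same odd part. Hence $c^-=(c')^-=0$.

(iii) If the class is $B$ modulo $A$, then $\sum_{\zeta^A=1}\zeta^{-B}\mathcal E_c(\zeta q)=0$. By Lemma~\ref{Split}, two of the summands $\zeta^{mn}G_c$ agree in $\bF$. Let $d>1$ be the order of the quotient of the two roots of unity. By \eqref{twist}, we have $\sum_{n\mid\omega}n\,c^-(n)=0$ whenever $d\nmid\omega$. M\"obius inversion gives $c^-(n)=0$ whenever $d\nmid n$.

(iv) Let $c(n)=n$. The $A$ series in question span the same space as the $\mathcal E_c(\zeta q)$ with $\zeta^A=1$. By \eqref{twist}, the summand $F=(mn)^j\zeta^{mn}G_c$ satisfies
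$$
\sigma_F(\omega)=2\,\omega^j\zeta^\omega\sum_{n\mid\omega}n^2.
$$
These functions of $\omega$ are linearly independent as $j$ and $\zeta$ vary. By Theorem~\ref{Lambert} (ii), the series $\Theta^{j+1}\log\mathcal E_c(\zeta q)$ are algebraically independent over $\cD$, and the claim follows. \qed

\begin{thebibliography}{99}

\bibitem{AM} M. Aljanabi, K. Mondal, \emph{Quantum modularity and resurgence of the $q$-Pochhammer symbol}, arXiv:2611.36965 (2026).

\bibitem{AOS} T. Amdeberhan, K. Ono, A. Singh, \emph{MacMahon's sums-of-divisors and allied $q$-series}, Adv. Math. \textbf{452} (2024), Paper No. 109820.

\bibitem{ABP} G. W. Anderson, W. D. Brownawell, M. A. Papanikolas, \emph{Determination of the algebraic relations among special $\Gamma$-values in positive characteristic}, Ann. of Math. \textbf{160} (2004), 237--313.

\bibitem{Andrews} G. E. Andrews, \emph{Further problems on partitions}, Amer. Math. Monthly \textbf{94} (1987), 437--439.

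\bibitem{AR} G. E. Andrews, S. C. F. Rose, \emph{MacMahon's sum-of-divisors functions, Chebyshev polynomials, and quasimodular forms}, J. Reine Angew. Math. \textbf{676} (2013), 97--103.

\bibitem{BD} D. Broadhurst, D. Dorigoni, \emph{Resurgent Lambert series with characters}, arXiv:2507.21352 (2025).

\bibitem{DVP} L. Di Vizio, F. Pellarin, \emph{The Carlitz module and a differential Ax--Lindemann--Weierstrass theorem for the Euler gamma function}, arXiv:2508.21237 (2025).

\bibitem{EPZ} S. Eterovi\'c, A. Padgett, R. Zhao, \emph{Bialgebraic varieties of the Gamma function}, arXiv:2509.24982 (2025).

\bibitem{FR} V. Fantini, C. Rella, \emph{Modular resurgence, $q$-Pochhammer symbols, and quantum operators from mirror curves}, arXiv:2506.08265 (2025).

\bibitem{GK} S. Garoufalidis, R. Kashaev, \emph{Resurgence of Faddeev's quantum dilogarithm}, arXiv:2008.12465 (2020).

\bibitem{HS} C. Hardouin, M. F. Singer, \emph{Differential Galois theory of linear difference equations}, Math. Ann. \textbf{342} (2008), 333--377.

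\bibitem{Kolchin} E. R. Kolchin, \emph{Differential algebra and algebraic groups}, Academic Press, New York, 1973.

\bibitem{Kubert} D. S. Kubert, \emph{The universal ordinary distribution}, Bull. Soc. Math. France \textbf{107} (1979), 179--202.

\bibitem{Lang} S. Lang, \emph{Relations de distributions et exemples classiques}, S\'eminaire Delange--Pisot--Poitou \textbf{19} (1977/78), Exp. No. 40.

\bibitem{Lech} C. Lech, \emph{A note on recurring series}, Ark. Mat. \textbf{2} (1953), 417--421.

\bibitem{MacMahon} P. A. MacMahon, \emph{Divisors of numbers and their continuations in the theory of partitions}, Proc. London Math. Soc. (2) \textbf{19} (1920), 75--113.

\bibitem{MS} C. Mitschi, D. Sauzin, \emph{Divergent series, summability and resurgence I}, Lecture Notes in Math. \textbf{2153}, Springer, 2016.

\bibitem{Pattern} \emph{Pattern-avoiding permutations and differential transcendence}, arXiv:2612.26140 (2026).

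\bibitem{Pupyrev} Yu. A. Pupyrev, \emph{Linear and algebraic independence of $q$-zeta values}, Math. Notes \textbf{78} (2005), 563--568.

\bibitem{RS} B. Richmond, G. Szekeres, \emph{The Taylor coefficients of certain infinite products}, Acta Sci. Math. (Szeged) \textbf{40} (1978), 347--369.

\bibitem{Titchmarsh} E. C. Titchmarsh, \emph{The theory of functions}, 2nd ed., Oxford University Press, 1939.

\bibitem{Zagier} D. Zagier, \emph{Periods of modular forms and Jacobi theta functions}, Invent. Math. \textbf{104} (1991), 449--465.

\bibitem{Zudilin} W. Zudilin, \emph{On three theorems of Folsom, Ono and Rhoades}, Proc. Amer. Math. Soc. \textbf{143} (2015), 1471--1476.

\end{thebibliography}
\end{document}
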